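\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\numberwithin{equation}{section}
\newcommand{\FF}{\mathbb F}
\newcommand{\p}{\mathfrak p}
\newcommand{\calA}{\mathcal A}
\newcommand{\calL}{\mathcal L}
\newcommand{\calR}{\mathcal R}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title{Roth's theorem for almost all algebraic power series of even degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mahler showed that Roth's theorem is false for Laurent series over a finite field $\FF_q$. We prove that it is true for almost all algebraic series of any given even degree $d\geq 4$, for every $q$. More precisely, order the series $\alpha\in\FF_q(\!(1/t)\!)$ of degree $d$ by the largest height of a coefficient of their monic minimal polynomial. Outside a set of density $0$, we have $-\log_q|\alpha-\beta|\leq 2h(\beta)+C_\alpha h(\beta)^{2/3}$ for all nonconstant $\beta\in\FF_q(t)$, where $h$ is the logarithmic height and $C_\alpha$ is effective. The inequality follows from a congruence condition on the minimal polynomial at a single auxiliary prime. In odd degree we obtain the exponent $2d/(d-1)$ in place of $2$.
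\end{abstract}

\maketitle

\section{Introduction}

Let $\FF_q$ be a finite field of characteristic $p$. We write $A=\FF_q[t]$, $F=\FF_q(t)$ and $F_\infty=\FF_q(\!(1/t)\!)$, and normalize the absolute value of $F_\infty$ by $|t|=q$.

\subsection{Background}
The \emph{height} of $\beta\in F$ is $h(\beta):=\max\{\deg u,\deg v\}$, where $\beta=u/v$ with $u,v\in A$ coprime. The \emph{approximation exponent} of $\alpha\in F_\infty-F$ is
\[
E(\alpha):=\limsup_{h(\beta)\to\infty}\frac{-\log_q|\alpha-\beta|}{h(\beta)}.
\]
If $\alpha$ is algebraic of degree $d$ over $F$, the arguments of Dirichlet and Liouville give $2\leq E(\alpha)\leq d$. The analogue of Roth's theorem would be the assertion $E(\alpha)=2$. Mahler \cite{Mah} observed that it fails: the series $\sum_{i\geq 0}t^{-q^i}$ has degree $q$ and exponent $q$.

This leaves the question of whether Roth's bound is the rule or the exception in characteristic $p$. See \cite[Chapter 9]{Tha} for an account of the subject. We show that in even degree it is the rule.

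\subsection{Density}
Let $\calA_d$ be the set of $\alpha\in F_\infty$ of degree $d$ over $F$. For $\alpha\in\calA_d$ with minimal polynomial $x^d+a_{d-1}x^{d-1}+\cdots+a_0\in F[x]$, put
\[
H(\alpha):=\max_i h(a_i).
\]
The \emph{density} of a subset $\mathcal S\subseteq\calA_d$ is the limit, if it exists,
\[
\lim_{n\to\infty}\frac{|\{\alpha\in\mathcal S:H(\alpha)\leq n\}|}{|\{\alpha\in\calA_d:H(\alpha)\leq n\}|}.
\]
The \emph{lower density} is the corresponding $\liminf$.

One can also scale the minimal polynomial so that its coefficients are coprime elements of $A$, and let $H'(\alpha)$ be their largest degree. The two orderings are not equivalent. Densities refer to $H$ unless we say otherwise.

\subsection{Main result}
Let $\calR_d$ be the set of $\alpha\in\calA_d$ for which there is a constant $C$ such that
\begin{equation}\label{E:Roth}
-\log_q|\alpha-\beta|\leq 2h(\beta)+C\,h(\beta)^{2/3}
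\end{equation}
for all nonconstant $\beta\in F$. Every $\alpha\in\calR_d$ has $E(\alpha)=2$.

\begin{thm}\label{T:main}
Fix an integer $d\geq 4$.
\begin{enumerate}
\item[(i)] If $d$ is even, then $\calR_d$ has density $1$.
\item[(ii)] If $d$ is even, then $\calR_d$ has positive lower density with respect to $H'$.
\item[(iii)] If $d$ is odd, then the set of $\alpha\in\calA_d$ with $E(\alpha)\leq 2d/(d-1)$ has density $1$.
\end{enumerate}
\end{thm}

\begin{remark}
\begin{enumerate}
\item[(i)] We do not prove that $E(\alpha)=2$ for almost all $\alpha$ of odd degree. Nor do we obtain density $1$ with respect to $H'$.
\item[(ii)] Let $\alpha\in\calR_d$, and let $s_n$ be the degree of the denominator of its $n$-th convergent. The next partial quotient has degree $s_{n+1}-s_n$, and (\ref{E:Roth}) gives $s_{n+1}-s_n=O(s_n^{2/3})$. Hence $s_n=O(n^3)$, and the $n$-th partial quotient has degree $O(n^2)$.
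\end{enumerate}
\end{remark}

\subsection{Explicit examples}
Theorem~\ref{T:main} comes from a criterion that is as easy to check as Eisenstein's. It applies to several places at once. For a place $v$ of $F$, let $F_v$ be the completion, with $|a|_v=q^{-\deg v\cdot\ord_v a}$.

\begin{thm}\label{T:criterion}
Let $P=c_dx^d+\cdots+c_0\in A[x]$ be separable and irreducible over $F$ of degree $d$. Suppose there are a nonzero prime ideal $\p$ of $A$ and an integer $0<m<d$ such that
\[
c_m\notin\p\qquad\text{and}\qquad c_i\in\p\ \text{ for all }i\neq m.
\]
Let $\Sigma$ be a finite set of places of $F$, and for each $v\in\Sigma$ let $\alpha_v$ be a root of $P$ in $\overline{F_v}$. Then there is an effectively computable $C$ such that
\[
\sum_{v\in\Sigma}\max\{0,-\log_q|\alpha_v-\beta|_v\}\leq\frac{d}{\min\{m,d-m\}}\,h(\beta)+C\,h(\beta)^{2/3}
\]
for all nonconstant $\beta\in F$.
\end{thm}

When $d=2m$, the coefficient of $h(\beta)$ is $2$. This gives examples for every $q$ and every even degree.

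\begin{thm}\label{T:example}
For each $m\geq 2$, the polynomial
\[
t(x-1)(x^{2m-1}+x-1)+x^m
\]
has a unique root $\alpha\in F_\infty$ with $|\alpha-1|<1$. This root has degree $2m$ and satisfies \eqref{E:Roth} with an effective constant.
\end{thm}

\subsection{Overview}
The hypothesis of Theorem~\ref{T:criterion} says that $m$ roots of $P$ reduce to $0$ above $\p$, and the others reduce to $\infty$. In \S\ref{S:two sets}, we state a theorem saying that a function $\beta$ on a curve cannot be very close to both of two such sets.

Its proof has two cases, according to whether certain functions built from $\beta$ are linearly independent over the field of $Q$-th powers, for a suitable power $Q$ of $p$. If they are, the Wronskian argument from characteristic $0$ works; see \S\ref{S:Wronskian}. If they are not, then $\beta$ is the restriction to the graph of Frobenius of a function on a product of two curves. This is what happens in Mahler's example. In \S\ref{S:Frobenius}, we bound the quality of such an approximation by restricting the same function to the fiber over the auxiliary prime.

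Theorem~\ref{T:criterion} is deduced in \S\ref{S:criterion}. In \S\ref{S:sieving}, we show that almost every polynomial has a suitable auxiliary prime, and prove Theorem~\ref{T:main}. The examples are treated in \S\ref{S:example}.

\subsection{Some earlier results}
Much of the literature concerns \emph{hyperquadratic} series. These are the $\alpha$ that are the image of some $\alpha^{p^e}$, with $e\geq1$, under a M\"obius transformation over $F$. They include Mahler's series, and also the cubic series with bounded partial quotients found by Baum and Sweet \cite{BS}. For all other algebraic series, Lasjaunias and de Mathan \cite{LdM} proved Thue's bound $E(\alpha)\leq\lfloor d/2\rfloor+1$, extending work of Osgood. Kim, Thakur and Voloch \cite{KTV} obtained bounds between those of Thue and Roth under hypotheses on Kodaira--Spencer maps.

The equality $E(\alpha)=2$ has been verified for special series by working out their continued fractions. One example is a quartic over $\FF_3$ studied by Buck and Robbins and by Lasjaunias \cite{Las}. Theorem~\ref{T:criterion} needs no information about the continued fraction.

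\subsubsection{Characteristic zero}
Over a constant field of characteristic $0$, Roth's theorem is due to Uchiyama \cite{Uch}. The Wronskian used in \S\ref{S:Wronskian} is that of Steinmetz \cite{Ste}, which Wang \cite{Wan} used to prove an effective Roth theorem for function fields. Its adaptation to characteristic $p$ relies on St\"ohr and Voloch \cite{SV} and on Garcia and Voloch \cite{GV}. So \S\ref{S:Wronskian} follows known lines, and the main point of the paper is the treatment of the remaining case in \S\ref{S:Frobenius}.

\subsection{Notation}
For a nonzero prime ideal $\p$ of $A$, put $N(\p)=|A/\p|$. Let $X$ be a smooth projective connected curve over an algebraically closed field. For a divisor $D$ on $X$, we write $D(x)$ for its multiplicity at a point $x$, and $L(D)$ for its Riemann--Roch space. For a rational function $\beta$, we write $(\beta)_\infty$ for its polar divisor and $\deg\beta$ for the degree of that divisor. Finally, $\ord_x^+\beta:=\max\{0,\ord_x\beta\}$.

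\section{Approximating two separated sets of functions}\label{S:two sets}

In \S\S\ref{S:two sets}--\ref{S:Frobenius}, we fix the following:
\begin{itemize}
\item an algebraically closed field $k$ of characteristic $p$,
\item a smooth projective connected curve $X$ over $k$, with genus $g$ and function field $K$,
\item a finite set $S$ of points of $X$,
\item distinct elements $\alpha_1,\ldots,\alpha_d$ of $K$,
\item a point $w$ of $X$ and a partition $\{1,\ldots,d\}=I\sqcup J$ such that
\begin{equation}\label{E:separated}
\ord_w\alpha_i>0\ \text{ for }i\in I,\qquad \ord_w\alpha_i<0\ \text{ for }i\in J.
\end{equation}
\end{itemize}
For $\beta\in K-\{\alpha_1,\ldots,\alpha_d\}$, define $\lambda_i(\beta):=\sum_{x\in S}\ord_x^+(\beta-\alpha_i)$.

\begin{thm}\label{T:two sets}
There is an effectively computable $C$, depending only on the above data, such that every nonconstant $\beta\in K-\{\alpha_1,\ldots,\alpha_d\}$ satisfies
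\[
\min\Big\{\sum_{i\in I}\lambda_i(\beta),\ \sum_{i\in J}\lambda_i(\beta)\Big\}\leq\deg\beta+C(\deg\beta)^{2/3}.
\]
\end{thm}

\subsection{The two cases}\label{SS:setup}
Fix such a $\beta$ and put $h:=\deg\beta\geq1$. For each $x\in S$, choose an index $i(x)$ that maximizes $\ord_x(\beta-\alpha_{i(x)})$. Define
\[
\nu_x:=\ord_x^+(\beta-\alpha_{i(x)}),\qquad \nu_I:=\sum_{i(x)\in I}\nu_x,\qquad\nu_J:=\sum_{i(x)\in J}\nu_x.
\]
For $j\neq i(x)$, the choice of $i(x)$ gives $\ord_x(\beta-\alpha_j)\leq\ord_x(\alpha_{i(x)}-\alpha_j)$. Therefore
\begin{equation}\label{E:lambda nu}
\sum_{i\in I}\lambda_i(\beta)\leq\nu_I+O(1),\qquad\sum_{i\in J}\lambda_i(\beta)\leq\nu_J+O(1).
\end{equation}
All implied constants in this section are effective and independent of $\beta$.

Fix an effective divisor $D$, independent of $\beta$, of degree $\delta\geq2g+1$ and with $\alpha_1,\ldots,\alpha_d\in L(D)$. Let $r\geq1$ be an integer and put $R:=(r+1)\delta$. Let $Q$ be a power of $p$ with
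\begin{equation}\label{E:Q}
Q\geq4rR.
\end{equation}
By Riemann--Roch, $L(rD)$ has dimension $u:=r\delta+1-g\geq r\delta/2$, and $L((r+1)D)$ has dimension $u+\delta$. Choose a basis $b_1,\ldots,b_{u+\delta}$ of $L((r+1)D)$ whose first $u$ elements span $L(rD)$. Consider the $N:=2u+\delta$ functions
\begin{equation}\label{E:functions}
b_1,\ldots,b_{u+\delta},\quad\beta b_1,\ldots,\beta b_u.
\end{equation}
The following propositions are proved in \S\ref{S:Wronskian} and \S\ref{S:Frobenius}.

\begin{prop}\label{P:independent}
If the functions \eqref{E:functions} are linearly independent over $K^Q$, then
\[
\nu_I+\nu_J\leq\big(2+\tfrac2r\big)\big(h+R+(2g+|S|)Q\big).
\]
\end{prop}

\begin{prop}\label{P:dependent}
If the functions \eqref{E:functions} are linearly dependent over $K^Q$, then
\[
\min\{\nu_I,\nu_J\}\leq h+\frac{T_0}{2r}+2\sqrt{gRT_0}+2R|S|,
\]
where $T_0:=4h+16gR$.
\end{prop}

\subsection{Proof of Theorem~\ref{T:two sets}}
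Take $r=\lceil h^{1/3}\rceil$, and let $Q$ be the least power of $p$ satisfying (\ref{E:Q}). Then $R=O(h^{1/3})$, $Q=O(h^{2/3})$ and $T_0=O(h)$. Proposition~\ref{P:independent} gives $\nu_I+\nu_J\leq2h+O(h^{2/3})$ in the first case. Proposition~\ref{P:dependent} gives $\min\{\nu_I,\nu_J\}\leq h+O(h^{2/3})$ in the second. So the latter inequality holds in both cases, and the theorem follows from (\ref{E:lambda nu}).

\section{Wronskians}\label{S:Wronskian}

\subsection{Order sequences}
For a separating element $z\in K$, let $\partial_z^{(e)}$, with $e\geq0$, be the Hasse derivatives. They satisfy $\partial_z^{(e)}z^j=\binom je z^{j-e}$. Let $\mathbf f=(f_1,\ldots,f_N)$ be a tuple of elements of $K$ that are linearly independent over $k$.

We recall some facts from \cite[\S1]{SV}, in particular Proposition~1.4 there. The rows $\partial_z^{(e)}\mathbf f$ span an $N$-dimensional vector space over $K$. Let $\varepsilon_1<\cdots<\varepsilon_N$ be those $e$ for which the row $\partial_z^{(e)}\mathbf f$ is not in the span of the earlier rows. Put
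\[
\sigma:=\varepsilon_1+\cdots+\varepsilon_N,\qquad W_z(\mathbf f):=\det\big(\partial_z^{(\varepsilon_i)}f_j\big)\neq0.
\]
The $\varepsilon_i$ do not depend on $z$, and do not change if $\mathbf f$ is multiplied by some $a\in K^\times$. For any other separating element $z'$, we have
\begin{equation}\label{E:SV}
W_z(a\mathbf f)=a^NW_z(\mathbf f),\qquad W_{z'}(\mathbf f)=(dz/dz')^\sigma W_z(\mathbf f).
\end{equation}
Replacing $\mathbf f$ by another basis of its $k$-span multiplies $W_z(\mathbf f)$ by an element of $k^\times$.

The next lemma is part of the criterion of Garcia and Voloch \cite{GV}.

\begin{lemma}\label{L:GV}
If $f_1,\ldots,f_N$ are linearly independent over $K^Q$, then $\varepsilon_N<Q$.
\end{lemma}
\begin{proof}
The operators $\partial_z^{(e)}$ with $e<Q$ are $K^Q$-linear. The elements $1,z,\ldots,z^{Q-1}$ form a basis of $K$ over $K^Q$, and the matrix $(\partial_z^{(e)}z^j)_{0\leq e,j<Q}$ is unitriangular. So the corresponding matrix for any basis of $K$ over $K^Q$ is invertible. Taking a basis that contains $f_1,\ldots,f_N$, we see that the rows $\partial_z^{(e)}\mathbf f$ with $e<Q$ already have rank $N$.
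\end{proof}

\subsection{Proof of Proposition~\ref{P:independent}}
Let $\mathbf f$ be the tuple (\ref{E:functions}). Lemma~\ref{L:GV} gives $\sigma\leq NQ$. The entries of $\mathbf f$ lie in $L(D')$, where $D':=(r+1)D+(\beta)_\infty$ has degree $R+h$.

For each point $x$ of $X$, choose a local parameter $\pi$ and set $\omega_x:=\ord_xW_\pi(\mathbf f)$. The second formula in (\ref{E:SV}) gives
\begin{equation}\label{E:total}
\sum_{x}\omega_x=\sigma(2g-2)\leq2gNQ.
\end{equation}
The first formula, with $a=\pi^{D'(x)}$, gives
\begin{equation}\label{E:everywhere}
\omega_x\geq-ND'(x).
\end{equation}

We claim that for $x\in S$,
\begin{equation}\label{E:on S}
\omega_x\geq u\nu_x-ND'(x)-NQ.
\end{equation}
By (\ref{E:everywhere}), we may assume $\nu_x>0$. Put $\alpha=\alpha_{i(x)}$. Since $\alpha b_j\in L((r+1)D)$ for $j\leq u$, the functions
\[
b_1,\ldots,b_{u+\delta},\quad(\beta-\alpha)b_1,\ldots,(\beta-\alpha)b_u
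\]
are another basis of the $k$-span of $\mathbf f$. Each has order at least $-D'(x)$ at $x$, and the last $u$ have order at least $\nu_x-D'(x)$. The operator $\partial_\pi^{(e)}$ lowers orders by at most $e$. Expanding the determinant gives $\omega_x\geq u\nu_x-ND'(x)-\sigma$, which proves the claim.

Sum (\ref{E:on S}) over $x\in S$ and (\ref{E:everywhere}) over $x\notin S$. Comparing with (\ref{E:total}), we obtain
\[
u(\nu_I+\nu_J)\leq N\big(h+R+(2g+|S|)Q\big).
\]
The proposition follows since $N/u=2+\delta/u\leq2+2/r$.

\section{The graph of Frobenius}\label{S:Frobenius}

We keep the notation of \S\ref{SS:setup} and assume that the functions (\ref{E:functions}) are linearly dependent over $K^Q$. So there are $y_j,z_j\in K^Q$, not all zero, with
\begin{equation}\label{E:relation}
\sum_{j=1}^{u+\delta}b_jy_j=\beta\sum_{j=1}^ub_jz_j.
\end{equation}

\begin{lemma}\label{L:nonzero}
Both sums in \eqref{E:relation} are nonzero.
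\end{lemma}
\begin{proof}
At a point outside the support of $D$, the space $L((r+1)D)$ has a basis whose orders of vanishing are distinct integers in $[0,R]$. These are distinct modulo $Q$, so the basis is linearly independent over $K^Q$. The same is then true of $b_1,\ldots,b_{u+\delta}$. Since $\beta\neq0$, if one sum vanished then both would, and all the $y_j$ and $z_j$ would be zero.
\end{proof}

\subsection{A function of two variables}
Let $X'$ be the smooth projective curve over $k$ with function field $K^Q$. It has genus $g$. The inclusion $K^Q\subseteq K$ gives a morphism $\varphi\colon X\to X'$ that is purely inseparable of degree $Q$, and hence bijective on points.

Let $Y:=X\times X'$, and let $\Gamma\subseteq Y$ be the graph of $\varphi$, which we identify with $X$. Let $\mathsf H$ and $\mathsf V$ be the numerical classes of the horizontal curves $X\times\{y\}$ and the vertical curves $\{x\}\times X'$. The normal bundle of $\Gamma$ is $\varphi^*T_{X'}$, so
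\begin{equation}\label{E:numbers}
\Gamma\cdot\mathsf V=1,\qquad\Gamma\cdot\mathsf H=Q,\qquad\Gamma^2=Q(2-2g).
\end{equation}

View the $b_j$ as functions on the first factor of $Y$, and the $y_j$ and $z_j$ as functions on the second. Define
\[
f:=\frac{\sum_jb_j\otimes y_j}{\sum_jb_j\otimes z_j}\in k(Y).
\]
By Lemma~\ref{L:nonzero}, $f$ is a unit at the generic point of $\Gamma$, and $f|_\Gamma=\beta$.

Let $\calL$ be the line bundle of the polar divisor of $f$. Then $f=s_0/s_1$, where $s_0$ and $s_1$ are sections of $\calL$ with only finitely many common zeros. Neither section vanishes identically on $\Gamma$. Define the nonnegative integers
\[
n:=\calL\cdot\mathsf V,\qquad e:=\calL\cdot\mathsf H.
\]
For general $y$, the integer $e$ is the degree of the restriction of $f$ to $X\times\{y\}$. This restriction is a ratio of two elements of $L((r+1)D)$. Therefore
\begin{equation}\label{E:e}
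e\leq R.
\end{equation}

\subsection{The degree of $\beta$}
We compare $h$ with $nQ$. The Hodge index theorem is used as in the usual proof of the Riemann hypothesis for curves.

\begin{lemma}\label{L:degree}
We have $nQ\leq h+T_0/(2r)+2\sqrt{gRT_0}$.
\end{lemma}
\begin{proof}
Since $\beta=(s_0/s_1)|_\Gamma$, we have
\[
h=\calL\cdot\Gamma-\sum_{x\in\Gamma}\dim_k\OO_{\Gamma,x}/(s_0,s_1).
\]
Each ring in the sum is a quotient of $\OO_{Y,x}/(s_0,s_1)$. Over all points of $Y$, the dimensions of the latter rings add up to $\calL^2$. Hence $\calL^2\geq0$ and
\begin{equation}\label{E:h lower}
h\geq\calL\cdot\Gamma-\calL^2.
\end{equation}

The classes $\calL_0:=\calL-n\mathsf H-e\mathsf V$ and $\Gamma_0:=\Gamma-\mathsf H-Q\mathsf V$ are orthogonal to $\mathsf H$ and $\mathsf V$. By the Hodge index theorem, the intersection form is negative semidefinite on such classes. We have $\calL_0^2=\calL^2-2ne$, and $\Gamma_0^2=-2gQ$ by (\ref{E:numbers}). It follows that $\calL^2\leq2ne$ and $|\calL_0^2|\leq2ne$. By Cauchy--Schwarz,
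\[
\calL\cdot\Gamma=nQ+e+\calL_0\cdot\Gamma_0\geq nQ-2\sqrt{genQ}.
\]

Put $T:=nQ$. By (\ref{E:Q}) and (\ref{E:e}), we have $2ne\leq T/(2r)$. So (\ref{E:h lower}) gives
\begin{equation}\label{E:T}
T\leq h+\frac T{2r}+2\sqrt{gRT}.
\end{equation}
Since $r\geq1$ and $2\sqrt{gRT}\leq T/4+4gR$, this implies $T\leq4h+16gR=T_0$. Substituting this bound into the right side of (\ref{E:T}) proves the lemma.
\end{proof}

\subsection{Orders of contact}
For each $i$, we regard $s_0-\alpha_is_1$ as a section of $\calL\otimes\mathrm{pr}_1^*\OO_X(D)$. It does not vanish identically on $\Gamma$, because $\beta\neq\alpha_i$. Let $Z_i$ be its divisor of zeros. For $x\in S$, let $\mu_x\geq0$ be the multiplicity in $Z_{i(x)}$ of the horizontal curve
\[
H_x:=X\times\{\varphi(x)\}.
\]

\begin{lemma}\label{L:contact}
For each $x\in S$, we have $\nu_x\leq Q\mu_x+2R$.
\end{lemma}
\begin{proof}
Write $Z_{i(x)}=\mu_xH_x+Z$, where $Z$ is effective and does not contain $H_x$. Then $Z\cdot H_x=e+\delta\leq2R<Q$.

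Let $\pi$ be a local parameter of $X$ at $x$. Then $\pi^Q\in K^Q$ is a local parameter of $X'$ at $\varphi(x)$, and we denote it by $\pi'$ when it is viewed on the second factor. The completed local ring of $Y$ at $(x,\varphi(x))$ is $k[\![\pi,\pi']\!]$. In these coordinates, $H_x$ is given by $\pi'=0$ and $\Gamma$ by $\pi'=\pi^Q$.

Let $\psi(\pi,\pi')$ be a local equation of $Z$. The order of $\psi(\pi,0)$ is at most $Z\cdot H_x\leq2R<Q$. Since
\[
\psi(\pi,\pi^Q)\equiv\psi(\pi,0)\pmod{\pi^Q},
\]
the series $\psi(\pi,\pi^Q)$ has the same order. So the local intersection number of $Z_{i(x)}$ with $\Gamma$ at this point is at most $Q\mu_x+2R$. On the other hand, this intersection number equals
\[
\ord_x(\beta-\alpha_{i(x)})+D(x)+\ord_x(s_1|_\Gamma).
\]
The last two terms are nonnegative, so the lemma follows.
\end{proof}

The next lemma is the only place where the hypothesis (\ref{E:separated}) is used.

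\begin{lemma}\label{L:special fiber}
At least one of the sums $\sum_{i(x)\in I}\mu_x$ and $\sum_{i(x)\in J}\mu_x$ is at most $n$.
\end{lemma}
\begin{proof}
Let $V_w:=\{w\}\times X'$. The line bundle $\calL|_{V_w}$ has degree $n$. Since $s_0$ and $s_1$ have only finitely many common zeros, at least one of them has nonzero restriction to $V_w$.

Suppose that $s_0|_{V_w}\neq0$. Take $x\in S$ with $i:=i(x)\in I$. The function $\alpha_i$ is regular on a neighborhood $U$ of $w$, and vanishes at $w$. So $s_0-\alpha_is_1$ is a section of $\calL$ over $U\times X'$ whose restriction to $V_w$ is $s_0|_{V_w}$. Twisting by $\mathrm{pr}_1^*\OO_X(D)$ changes only the vertical part of a divisor, so this section has multiplicity $\mu_x$ along $H_x$. Hence $s_0|_{V_w}$ vanishes to order at least $\mu_x$ at $(w,\varphi(x))$. These points are distinct for distinct $x$, and therefore $\sum_{i(x)\in I}\mu_x\leq n$.

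Suppose instead that $s_1|_{V_w}\neq0$. For $i\in J$, the function $\alpha_i^{-1}$ vanishes at $w$. The same argument, applied to $s_1-\alpha_i^{-1}s_0=-\alpha_i^{-1}(s_0-\alpha_is_1)$, gives $\sum_{i(x)\in J}\mu_x\leq n$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:dependent}}
Lemmas~\ref{L:contact} and \ref{L:special fiber} give $\min\{\nu_I,\nu_J\}\leq nQ+2R|S|$. Now apply Lemma~\ref{L:degree}. This also completes the proof of Theorem~\ref{T:two sets}.

\section{Proof of Theorem~\ref{T:criterion}}\label{S:criterion}

Let $\alpha_1,\ldots,\alpha_d$ be the roots of $P$. Put $k=\overline{\FF}_q$ and $K=k(t,\alpha_1,\ldots,\alpha_d)$, and let $M:=[K:k(t)]$. Let $X$ be the curve over $k$ with function field $K$, and let $S$ be the set of its points above $\Sigma$.

Choose a point $w$ of $X$ above $\p$. The Newton polygon of $P$ at $w$ attains its minimum only at the vertex $(m,0)$. So exactly $m$ roots have positive order at $w$, and the other $d-m$ have negative order. Thus (\ref{E:separated}) holds with $|I|=m$ and $|J|=d-m$.

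Take a nonconstant $\beta\in F$. It is not a root of $P$, and as a function on $X$ it has degree $Mh(\beta)$. The extension $K/F$ is Galois. Its Galois group fixes $\beta$, permutes the valuations $\ord_x$ with $x\in S$, and acts transitively on the $\alpha_i$. Therefore the numbers $\lambda_i(\beta)$ have a common value $\lambda$.

Let $\Lambda$ be the left side of the inequality in Theorem~\ref{T:criterion}. Consider a point $x\in S$ above $v\in\Sigma$, with ramification index $e_x$. The valuation $e_x^{-1}\ord_x$ is induced by an $F$-embedding $K\hookrightarrow\overline{F_v}$, and this embedding sends some $\alpha_i$ to $\alpha_v$. Hence
\[
\sum_{i=1}^d\ord_x^+(\beta-\alpha_i)\geq e_x\max\{0,\ord_v(\beta-\alpha_v)\}.
\]
We have $\sum_{x\mid v}e_x=M\deg v$, so summing over $x\in S$ gives $d\lambda\geq M\Lambda$. Theorem~\ref{T:two sets} now yields
\[
\min\{m,d-m\}\,\frac{M\Lambda}{d}\leq\min\{m,d-m\}\,\lambda\leq Mh(\beta)+C\big(Mh(\beta)\big)^{2/3}.
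\]
This is the required inequality, with a new effective constant.

\section{Sieving}\label{S:sieving}

We now show that an auxiliary prime almost always exists. The argument is a standard one with Euler products; compare \cite[\S9]{Zyw}.

\subsection{Counting coprime tuples}\label{SS:counting}
Fix $s\geq2$, and consider the $s$-tuples of elements of $A$ of degree at most $n$. For a fixed nonzero modulus and all large $n$, their residues and their coefficients of $t^n$ are independent and uniformly distributed. The proportion of tuples that are nonzero and have a common prime factor of degree greater than $j$ is at most $\sum_{\deg\p>j}N(\p)^{-s}$. This tends to $0$ as $j\to\infty$, uniformly in $n$.

Now require the entries to be coprime, and impose congruence conditions at finitely many primes together with a condition on the coefficients of $t^n$. By the preceding remarks, the limiting proportion of such tuples is the product of the local proportions. All but finitely many factors equal $1-N(\p)^{-s}$, so the product is positive if each factor is.

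Each $a\in F$ with $h(a)\leq n$ equals $u/v$ for exactly $q-1$ coprime pairs $(u,v)$ of degree at most $n$. Only $q-1$ coprime pairs have $v=0$. So for any finite set of primes, the events that $a$ has a pole at $\p$ are independent in the limit, with probabilities
\[
\theta_\p:=\frac{N(\p)^{-1}-N(\p)^{-2}}{1-N(\p)^{-2}}=\frac1{N(\p)+1}.
\]

Let $\mathcal P(n)$ be the set of polynomials $x^d+a_{d-1}x^{d-1}+\cdots+a_0\in F[x]$ with $h(a_i)\leq n$ for all $i$. Put $m:=\lfloor d/2\rfloor$. Let $\mathcal B(n)\subseteq\mathcal P(n)$ consist of the polynomials for which there is no prime $\p$ of $A$ at which $a_m$ has a pole and the other $a_i$ do not.

\begin{lemma}\label{L:bad}
We have $|\mathcal B(n)|/|\mathcal P(n)|\to0$ as $n\to\infty$.
\end{lemma}
\begin{proof}
For every $j\geq1$, we have
\[
\limsup_{n\to\infty}\frac{|\mathcal B(n)|}{|\mathcal P(n)|}\leq\prod_{\deg\p\leq j}\big(1-\theta_\p(1-\theta_\p)^{d-1}\big).
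\]
Since $\theta_\p\leq1/3$ and $\sum_\p N(\p)^{-1}$ diverges, the product tends to $0$ as $j\to\infty$.
\end{proof}

\begin{lemma}\label{L:many}
There is a $c>0$ such that $|\{\alpha\in\calA_d:H(\alpha)\leq n\}|\geq c\,|\mathcal P(n)|$ for all large $n$.
\end{lemma}
\begin{proof}
Write $a_i=u_i/v_i$ with $u_i$ and $v_i$ coprime of degree at most $n$. Impose the following conditions for all $i$:
\begin{itemize}
\item $u_i\equiv t$ and $v_i\equiv1\pmod{t^2}$,
\item $v_i$ is monic of degree $n$,
\item the coefficient of $t^n$ in $u_i$ is $-1$ if $i=1$, and is $0$ otherwise.
\end{itemize}
They hold for a positive limiting proportion of $\mathcal P(n)$. The first makes the polynomial Eisenstein at $t$, and hence irreducible. The other two make it congruent to $x^d-x$ modulo $1/t$. By Hensel's lemma, the simple root $0$ of $x^d-x$ lifts to a root in $F_\infty$. Distinct polynomials give distinct elements of $\calA_d$.
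\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}
Take $\alpha\in\calA_d$ with $H(\alpha)\leq n$ whose minimal polynomial is not in $\mathcal B(n)$. This polynomial is separable, since $F_\infty/F$ is a separable extension. Let $\p$ be a prime at which only $a_m$ has a pole. Multiplying by the least common denominator of the $a_i$ gives a polynomial in $A[x]$ in which the coefficient of $x^m$ is the only one not in $\p$.

We can therefore apply Theorem~\ref{T:criterion} with $\Sigma=\{\infty\}$. It gives $\alpha\in\calR_d$ when $d$ is even, and $E(\alpha)\leq d/m=2d/(d-1)$ when $d$ is odd. We have excluded at most $d\,|\mathcal B(n)|$ series, so (i) and (iii) follow from Lemmas~\ref{L:bad} and \ref{L:many}.

For (ii), let $d=2m$. Consider the polynomials $P=\sum_{i=0}^dc_ix^i$ whose coefficients are coprime elements of $A$ of degree at most $n$, and which satisfy the following:
\begin{itemize}
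\item $c_d\equiv1\pmod{t^2}$, and $c_i\equiv t\pmod{t^2}$ for $i<d$,
\item the coefficient of $t^n$ in $P$ is $x^d-x$,
\item $P\equiv x^m\pmod{t+1}$.
\end{itemize}
By \S\ref{SS:counting} with $s=d+1$, there is a $c'>0$ such that there are at least $c'q^{(d+1)(n+1)}$ of them for all large $n$. As in Lemma~\ref{L:many}, each is irreducible and has a root in $F_\infty$. This root lies in $\calR_d$, by Theorem~\ref{T:criterion} with $\p=(t+1)$. Distinct $P$ give distinct roots, since $P$ is primitive and $c_d$ is monic. There are at most $d\,q^{(d+1)(n+1)}$ series $\alpha\in\calA_d$ with $H'(\alpha)\leq n$, so (ii) follows.

\section{Proof of Theorem~\ref{T:example}}\label{S:example}

Put $G(x):=(x-1)(x^{2m-1}+x-1)$ and $P:=tG(x)+x^m$. Since $G(0)=1$, the polynomials $G$ and $x^m$ are coprime. As $P$ has degree $1$ in $t$, it is irreducible in $\FF_q[t,x]$, and hence in $F[x]$. Its degree in $x$ is $2m$.

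We have $t^{-1}P\equiv G$ modulo $1/t$, and $1$ is a simple root of $G$. By Hensel's lemma, $P$ has a unique root $\alpha\in F_\infty$ with $|\alpha-1|<1$. This root is simple, so $P$ is separable. Finally, $P\equiv x^m\pmod t$. Theorem~\ref{T:criterion} with $\p=(t)$ and $\Sigma=\{\infty\}$ gives (\ref{E:Roth}).

\end{document}
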